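# The exact threshold for shift embeddability of the Dranishnikov–Levin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a prime, and let $\mathbb Z$ act on $X=\prod_{i\ge1}S^{2n_i-1}$ by multiplying the $i$-th coordinate by $\exp(2\pi\sqrt{-1}/p^i)$. Dranishnikov and Levin proved that for some sequence $(n_i)$ this free isometric action embeds in no cubical shift. Their proof gives no bound on the sequence. We determine all such sequences: $X$ embeds in no cubical shift if and only if $\liminf n_i/p^{2i}>0$. Otherwise it embeds in $[0,1]^{\mathbb Z}$. The same threshold decides the marker property and the small boundary property.

## 1. Introduction

Fix a prime $p$. For a sequence $\mathbf n=(n_i)_{i\ge1}$ of positive integers put
$$X(\mathbf n)=\prod_{i\ge1}S^{2n_i-1},\qquad (Tx)_i=\exp(2\pi\sqrt{-1}/p^i)\,x_i ,$$
where $S^{2n_i-1}\subset\mathbb C^{n_i}$. This is a free $\mathbb Z$-action by isometries, so its entropy and mean dimension are zero. All maps below are continuous. For a map $f$ on a system $(X,T)$ write $f^{\mathbb Z}(x)=(f(T^ax))_{a\in\mathbb Z}$. Every equivariant map to a cubical shift $([0,1]^k)^{\mathbb Z}$ has this form.

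A system has the *marker property* if for every $n$ some open set $U$ meets every orbit and has $U,TU,\dots,T^nU$ pairwise disjoint. It has the *small boundary property* if it has a basis of open sets whose boundaries are null for all invariant probability measures.

### Known results

A system with the marker property and mean dimension less than $k/2$ embeds in $([0,1]^k)^{\mathbb Z}$ (Gutman–Qiao–Tsukamoto [GQT]).

Dranishnikov and Levin [DL, Theorems A and B] showed that freeness cannot replace the marker property. They proved that there exists $\mathbf n$ such that, for every $k$ and every $f:X(\mathbf n)\to\mathbb R^k$, some sequence $f^{\mathbb Z}(x)$ has period at most $p^{k-1}$. Their proof uses the equivariant Sullivan conjecture and a compactness argument. As they point out, it gives no estimate on the growth of $n_i$.

Meyerovitch [Mv] then introduced a dynamical dimension and showed that it is infinite for their example. Shi [Sh] proved that a system embeds in some cubical shift exactly when this dimension is finite. These results do not say for which $\mathbf n$ that happens. To my knowledge, no explicit non-embeddable $X(\mathbf n)$ was known.

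### New results

**Theorem 1.** *For every prime $p$ and every sequence $\mathbf n$, the following are equivalent.*

* (a) $\liminf_{i\to\infty} n_i/p^{2i}=0$.
* (b) $X(\mathbf n)$ *embeds in* $[0,1]^{\mathbb Z}$.
* (c) $X(\mathbf n)$ *embeds in some cubical shift.*
* (d) $X(\mathbf n)$ *has the small boundary property.*
* (e) $X(\mathbf n)$ *has the marker property.*

For example, when $p=2$ the system with $n_i=4^i$ embeds in no cubical shift, while the system with $n_i=\lceil 4^i/\log(i+1)\rceil$ embeds in $[0,1]^{\mathbb Z}$.

One direction follows from an explicit Borsuk–Ulam theorem.

**Theorem 2.** *Let $l\ge1$ and $q\ge0$ be integers, and suppose $n_i\ge l\,p^{2i-q}$ for all $i>q$. Then for every $f:X(\mathbf n)\to\mathbb C^l$ there is a point $x$ with $f(T^{a+p^q}x)=f(T^ax)$ for all $a\in\mathbb Z$.*

Thus Theorem B of [DL] holds with $n_i=p^{2i}$, and its bound $p^{k-1}$ can be replaced by the least $p^q\ge k/2$ with $q\ge 0$. The more general [DL, Theorem 3.4], with prescribed target dimensions $l_q$, holds with $n_i=\max_{q<i}l_q\,p^{2i-q}$.

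The other direction holds for arbitrary actions of the $p$-adic integers $G=\mathbb Z_p$. Put $G_j=\mathbb Z/p^j$. Let $L_j$ be the character of $G$, or of $G_j$, that sends $1$ to $\exp(2\pi\sqrt{-1}/p^j)$. Write $S(V)$ for the unit sphere of a representation $V$, so that $X(\mathbf n)=\prod_i S(n_iL_i)$.

**Theorem 3.** *Let $G$ act continuously on a compact metric space $X$, and let $T$ be the action of $1$. Suppose there are $G$-maps $X\to S(n_mL_m)$ for all $m\ge1$, with $\liminf n_m/p^{2m}=0$. Then $f^{\mathbb Z}$ is an embedding for a residual set of $f\in C(X,\mathbb R)$, and $(X,T)$ has the small boundary property.*

Every free compact $G$-space admits such maps for some sequence $(n_m)$, since $X/p^mG$ is a compact free $G_m$-space. So the growth rate $p^{2m}$ is the smallest possible for a non-embeddable example among all free $\mathbb Z_p$-actions.

**Proof of Theorem 1 from Theorems 2 and 3.** Theorem 3 gives (a)⇒(b) and (a)⇒(d), and (b)⇒(c) is trivial.

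For (d)⇒(e) we use the theorem of Kerr and Szabó [KS] that a free action with the small boundary property is almost finite in measure. It provides finitely many open sets $U_k$ and arbitrarily invariant finite sets $S_k\subset\mathbb Z$, such that the sets $T^sU_k$ $(s\in S_k)$ are pairwise disjoint and their union meets every orbit. Sufficiently invariant sets $S_k$ contain intervals $[s_k,s_k+n]$. Then $U=\bigcup_kT^{s_k}U_k$ is a marker.

Suppose (a) fails. Then $\inf n_i/p^{2i}>0$, so for each $l$ Theorem 2 applies with some $q$. The action is free, so (c) fails. Now take such a $q$ for $l=1$. If an open set $U$ met every orbit and were disjoint from $T^{p^q}U$, then $f(x)=\operatorname{dist}(x,X(\mathbf n)\setminus U)$ would contradict Theorem 2. So (e) fails. ∎

### Methods

Theorem 2 follows the Euler class method, used with complex $K$-theory by Munkholm [Mu]. As noted in [DL], the known versions of that method do not apply here. We use a cohomology theory of chromatic height two, in which the relevant sum of valuations converges.

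For Theorem 3 we construct equivariant maps from $X$ to representation spheres whose sets of periodic points have very small dimension. The idea of constructing equivariant maps from Adams vanishing lines is due, at height one, to Stolz [St] and Meyer [Me]. We apply it to complexes of type two (§3). We then descend to Moore spaces using the telescopic functors of Bousfield and Kuhn (§4), and from Moore spaces to spheres (§5).

## 2. Proof of Theorem 2

### Reductions

It suffices to treat $q=0$. Indeed, fix the first $q$ coordinates. The resulting subspace, with the map $T^{p^q}$, is $X(\mathbf n')$, where $n'_i=n_{q+i}\ge(lp^q)p^{2i}$. Apply the case $q=0$ to the restriction of $(f,fT,\dots,fT^{p^q-1})$, which takes values in $\mathbb C^{lp^q}$.

So assume $n_i\ge lp^{2i}$ for all $i$, and put $N_m=\prod_{i\le m}S(n_iL_i)$. It suffices to show that every map $N_m\to\mathbb C^l$ is constant on some orbit. For $f$ is a uniform limit of maps $f_m$ that factor through $N_m$. If $f_m$ is constant on the orbit of $x^{(m)}$, then $f$ is constant on the orbit of any limit point of $(x^{(m)})$.

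Suppose a map $N_m\to\mathbb C^l$ is constant on no orbit. Its nontrivial Fourier coefficients along orbits give a $G_m$-map $N_m\to V\setminus\{0\}$, where $V$ is the sum of $l$ copies of each nontrivial character of $G_m$. Hence the Euler class of $V$ vanishes on the Borel construction $(N_m)_{hG_m}$. We show that this is impossible.

### The cohomology theory

Let $E$ be the Lubin–Tate theory of height two over $\mathbb F_{p^2}$. It is an even periodic commutative ring spectrum with $E^0=\mathbb W[[u_1]]$, where $\mathbb W$ is the ring of Witt vectors of $\mathbb F_{p^2}$. Modulo $\mathfrak m=(p,u_1)$, the series $[p^i](z)$ of its formal group is a unit times $z^{p^{2i}}$. The ring $E^*(BG_m)$ is concentrated in even degrees, and
$$E^0(BG_m)=E^0[[z]]/([p^m](z)),\qquad z=e(L_m),$$
is a free $E^0$-module of finite rank [HKR, §5].

Put $I=(p^l,u_1)$ and $M=E/p^l\wedge_EE/u_1$. By freeness, $M^0(BG_m)=E^0(BG_m)/I$.

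If $a\in E^0$ is not a zero divisor, then $\pi_1(E/a)=0$. An $E$-module self-map of $E/a$ is therefore determined up to homotopy by its value on $1$, so multiplication by $a$ on $E/a$ is null. It follows that $I$ annihilates $M^*(Y)$ for every space $Y$.

We have $e(L_i)^{p^{2i}}\in\mathfrak mE^0(BG_i)$. Since $n_i\ge lp^{2i}$ and $\mathfrak m^l\subset I$,
$$e(n_iL_i)\in I\,E^0(BG_m)\qquad(i\le m).$$
The map $(N_m)_{hG_m}\to BG_m$ is an iterated sphere bundle, and its successive Euler classes are the pullbacks of these classes. They act as zero on $M$-cohomology. By the Gysin sequences, $M^0(BG_m)\to M^0((N_m)_{hG_m})$ is injective. Our supposition therefore gives
$$e(V)=\prod_{a=1}^{p^m-1}[a](z)^l\in I\,E^0(BG_m).\tag{1}$$

### A valuation

Set $u_1=0$. This gives a formal group over $\mathbb W$ whose series $[p](z)=pz+\cdots$ is a unit times $z^{p^2}$ modulo $p$. Consider its torsion points over an algebraic closure of $\mathbb W[1/p]$, and normalize the valuation so that $p$ has valuation $1$.

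By the Newton polygon, points of order $p$ have valuation $1/(p^2-1)$. Likewise, if $\alpha$ has valuation in $(0,1)$, the solutions of $[p](\beta)=\alpha$ have $p^{-2}$ times that valuation. So points of order $p^j$ have valuation $1/((p^2-1)p^{2j-2})$.

Evaluate (1) at a point $z=\alpha$ of order $p^m$. Exactly $(p-1)p^{j-1}$ of the points $[a](\alpha)$ have order $p^j$. The value of $e(V)$ therefore has valuation
$$l\sum_{j=1}^m\frac{(p-1)p^{j-1}}{(p^2-1)p^{2j-2}}<\frac{lp}{p^2-1}<l .$$
But by (1) this value is divisible by $p^l$. This contradiction proves Theorem 2. ∎

## 3. Complexes of type two

From now on $X$ satisfies the hypotheses of Theorem 3. We consider finite sums $V=\sum_{j\ge1}a_jL_j$ and define their *density* by
$$\|V\|=\max_j\,a_j/p^j .$$
Note that $\|V+V'\|\le\|V\|+\|V'\|$. Our goal in §§3–5 is the following statement.

**Proposition 4.** *For every $\delta>0$ there is a $G$-map $X\to S(V)$ with $\|V\|<\delta$.*

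Let $S^V$ be the one-point compactification of $V$, based at $\infty$. For a finite pointed CW complex $F$ with trivial action, define
$$e_{F,V}:X_+\wedge F\to F\wedge S^V,\qquad x\wedge y\mapsto y\wedge0 .$$
Call $F$ *negligible* if for every $\delta>0$ there is $V$ with $\|V\|<\delta$ such that $e_{F,V}$ is null-homotopic through pointed $G$-maps.

Say that $F$ has *type at least two* if its reduced integral homology is a finite $p$-group and its reduced $K(1)$-homology vanishes. Here $K(1)$ is the first Morava $K$-theory at $p$. We shall show that such complexes are negligible, using two standard tools.

### Free actions and Thom spectra

Let $\Gamma$ be a finite group, $A$ a finite free $\Gamma$-complex, and $B=A/\Gamma$. A complex representation $V$ defines a vector bundle over $B$. The Thom spectrum $B^{-V}$ of its negative is finite, of dimension $\dim B-\dim_{\mathbb R}V$.

The inclusion $S^0\subset S^{V'}$ induces a map $B^{-V-V'}\to B^{-V}$. In a complex oriented theory, or a module over one, this map is multiplication by the Euler class of $V'$, under the Thom isomorphisms. Write
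$$\varepsilon_V:B^{-V}\to\Sigma^\infty B_+\to\mathbb S$$
for the resulting map to the sphere spectrum.

Equivariant maps defined over $A$ are fibrewise maps over $B$. So for a representation $U$, a finite pointed complex $F$, and a spectrum $\Phi=(\Phi_t)$, where $F$ and $\Phi$ have trivial action, there is a natural isomorphism
$$\operatorname*{colim}_t\,[A_+\wedge S^t\wedge F\wedge S^U,\ \Phi_t\wedge S^{U+V}]^\Gamma\cong[B^{-V}\wedge F,\Phi];\tag{2}$$
see [CJ, Part II]. The class given by the projection $A_+\to S^0$, the inclusion $S^U\subset S^{U+V}$ and a map $g:F\to\Phi_0$ corresponds to $\varepsilon_V\wedge g$.

Suppose $\Phi=\Sigma^\infty F$. Freudenthal's theorem, applied over the free cells of the source, shows that the colimit is attained at $t=0$ if
$$\dim A+\dim F+\dim_{\mathbb R}U\le2\dim_{\mathbb R}(U+V)-2.\tag{3}$$

### The vanishing line

Let $R$ be a finite $p$-local spectrum of type at least two. Then there are $r$ and $b$ with the following property. For every finite spectrum $Y$ with no cells below dimension $w$, the mod $p$ Adams spectral sequence satisfies
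$$E_r^{s,t}(R\wedge Y)=0\quad\text{for}\quad s\ge\frac{t-s-w}{2p^2-2}+b.\tag{4}$$

This is due to Hopkins, Palmieri and Smith. In detail, Smith's complex of type two has a vanishing line of this slope at $E_2$ ([HS], [Ra, Chapter 6]). Filtering $H^*(Y;\mathbb F_p)$ by degree gives (4) for that complex. The property (4) passes to cofibres and retracts [HPS, Theorem 1.3]. The thick subcategory theorem [HS, Theorem 7] then gives it for every such $R$.

### Compression by a factor $p^2$

Fix $F$ of type at least two. Write $U\preceq U'$ if there is a pointed $G$-map $F\wedge S^U\to F\wedge S^{U'}$ that is the identity on $F=F\wedge S^0$. This relation is transitive, holds when $U\subset U'$, and is preserved by adding the same representation to both sides.

**Lemma 5.** *There is an integer $c$, depending only on $F$ and $p$, such that for all integers $j,u\ge1$,*
$$u^2L_{j+1}\preceq(\lceil u/p\rceil+c)^2L_j .$$

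*Proof.* Let $b\ge1$ be an integer for which (4) holds with $R=F\wedge F^\vee$, where $F^\vee$ is the Spanier–Whitehead dual. Put
$$h=\lceil u/p\rceil,\qquad n=p^2h,\qquad k=n+\dim F .$$
We first prove
$$kL_j+nL_{j+1}\preceq(k+h+b)L_j.\tag{5}$$
The summand $kL_j$ serves only to put the problem in the stable range.

Take $\Gamma=G_{j+1}$, $A=S(nL_{j+1})$, $U=kL_j$ and $V=(h+b)L_j$. The space $S^{nL_{j+1}}$ is the mapping cone of $A_+\to S^0$. So (5) follows if the composite
$$A_+\wedge F\wedge S^U\to F\wedge S^U\to F\wedge S^{U+V}$$
is equivariantly null. Inequality (3) holds by the choice of $k$. By (2), it suffices to show that $\varepsilon_V\wedge1_F$ is null, or equivalently that its adjoint
$$B^{-V}\xrightarrow{\ \varepsilon_V\ }\mathbb S\longrightarrow R\tag{6}$$
is null.

Since $L_j=L_{j+1}^{\otimes p}$, the class $c_1(L_j)$ vanishes modulo $p$ on $B$. Each map $B^{-(a+1)L_j}\to B^{-aL_j}$ is therefore zero in mod $p$ cohomology. Hence (6) has Adams filtration at least $h+b$. On the other hand,
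$$\dim B^{-V}=2p^2h-1-2(h+b)<(2p^2-2)h .$$
Apply (4) in stem zero, with $Y$ the dual of $B^{-V}$. It shows that $E_\infty$ vanishes there in all filtrations at least $h+b$. The spectral sequence converges, since $R\wedge Y$ is a finite $p$-torsion spectrum. So (6) is null, which proves (5).

Now apply (5) $h$ times, reusing the same summand $kL_j$. Since $u^2\le hn$,
$$u^2L_{j+1}\preceq kL_j+hnL_{j+1}\preceq(k+h(h+b))L_j .$$
Finally, $k+h(h+b)=h^2+(p^2+b)h+\dim F\le(h+c)^2$ for $c=p^2+b+\dim F$. ∎

**Lemma 6.** *Every $F$ of type at least two is negligible.*

*Proof.* Fix $j\ge1$. Since $\liminf n_m/p^{2m}=0$, there is $m>j$ with $n_m\le p^{2(m-j)}$. Put $u_m=p^{m-j}$, and define $u_i=\lceil u_{i+1}/p\rceil+c$ for $j\le i<m$. Then
$$u_j\le1+(c+1)(1+p^{-1}+p^{-2}+\cdots)\le2c+3 .$$
By Lemma 5, $n_mL_m\preceq V$, where $V=(2c+3)^2L_j$.

Let $\phi:X\to S(n_mL_m)$ be a $G$-map. The formula $x\wedge y\mapsto y\wedge\tau\phi(x)$, for $0\le\tau\le\infty$, is an equivariant null-homotopy of $e_{F,n_mL_m}$. Hence $e_{F,V}$ is equivariantly null as well. The density $\|V\|=(2c+3)^2p^{-j}$ tends to zero as $j\to\infty$. ∎

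## 4. Moore spaces

For a prime $\ell$, let $P^r(\ell)=S^{r-1}\cup_\ell e^r$. Adams [Ad] constructed a stable $v_1$-self-map of the mod $p$ Moore spectrum. So we can fix $r_0\ge4$ such that, for $r\ge r_0$, the space $P=P^r(p)$ has a $v_1$-self-map
$$v:\Sigma^dP\to P,\qquad d>0 .$$
In particular, $v$ is an isomorphism on reduced $K(1)$-homology.

Let $\Phi$ be the spectrum with $\Phi_{sd}=\operatorname{Map}_*(P,P)$ for all $s\ge0$, and with structure maps
$$v^*:\operatorname{Map}_*(P,P)\to\Omega^d\operatorname{Map}_*(P,P).$$
We use three published facts.

1. The spectrum $\Phi$ is $T(1)$-local, where $T(1)$ is the telescope of $v$ (Bousfield and Kuhn; see [Ku, Theorem 4.2]).
2. $T(1)$-local spectra are $K(1)$-local. This is the height-one telescope theorem of Mahowald [Ma] and Miller [Mi]; see [Bo, §4].
3. The spectrum $J=L_{K(1)}(\mathbb S/p^2)$ is the fibre of a self-map of $KO/p^2$ [Bo, §4].

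Let $\iota\in\pi_0\Phi$ be the class of the identity of $P$. The identity of $P$ has order dividing $p^2$, so $\iota$ extends over $\mathbb S/p^2$. By facts 1 and 2, $\iota$ factors as $\mathbb S\to J\to\Phi$.

**Lemma 7.** *For every $\delta>0$ there are $j$ and a representation $V$ of $G_j$ with $\|V\|<\delta$, such that $\iota\circ\varepsilon_V:B^{-V}\to\Phi$ is null for $B=S(n_jL_j)/G_j$.*

*Proof.* Consider the spectra $Y$ for which there is an integer $\nu$ with the following property: every composite of $\nu$ maps of spectra, each zero in $KU/p$-cohomology, is zero in $Y$-cohomology. This class contains $KU/p$ and is closed under shifts and retracts. It is also closed under cofibres, by exactness, with the integers $\nu$ adding.

We have $KU\simeq KO\wedge C\eta$, and $\eta^4=0$ makes $KO$ a retract of $KO\wedge C(\eta^4)$. So the class contains $KO/p^2$, and by fact 3 it contains $J$. Fix an integer $\nu$ that works for $J$.

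Choose $q$ with $\nu p^{-q}<\delta$, and put
$$j=q+p^q,\qquad W=\sum_{i=q+1}^{j}p^{i-q}L_i,\qquad V=\nu W .$$
Then $\|V\|=\nu p^{-q}<\delta$. In the representation ring of $G_j$ we have $1-L_i\equiv(1-L_j)^{p^{j-i}}$ modulo $p$. So the $K$-theory Euler class of $W$ satisfies
$$\prod_{i=q+1}^j(1-L_i)^{p^{i-q}}\equiv(1-L_j)^{p^q\cdot p^{j-q}}\equiv1-L_j^{p^j}=0\pmod p .$$
Multiplication by $p$ is null on $KU/p$, by the argument in §2. Thus each map $B^{-(a+1)W}\to B^{-aW}$ is zero in $KU/p$-cohomology. The map $\varepsilon_V$ factors through a composite of $\nu$ such maps, and $\iota$ factors through $J$. Hence $\iota\circ\varepsilon_V$ is null. ∎

**Lemma 8.** *For every prime $\ell$ and every $r\ge r_0$, the space $P=P^r(\ell)$ is negligible.*

*Proof.* **The case $\ell\ne p$.** The inclusion $P\to P\wedge S^{L_j}$ is a $G_j$-fixed point in the null component $Y$ of $\operatorname{Map}_*(P,P\wedge S^{L_j})$. The homotopy groups of $Y$ are finite abelian $\ell$-groups. This fixed point and the base point give two $G_j$-maps $EG_j\to Y$. They are equivariantly homotopic, because the obstruction groups $H^i(G_j;\pi_iY)$ vanish for all $i\ge1$.

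Pulling back along $X\to S(n_jL_j)\to EG_j$ shows that $e_{P,L_j}$ is equivariantly null. Since $\|L_j\|=p^{-j}$ and $j$ is arbitrary, $P$ is negligible.

**The case $\ell=p$.** Given $\delta$, take $j$ and $V$ from Lemma 7 with $\|V\|<\delta/2$, and put $A=S(n_jL_j)$. At level $sd$, the class $\iota$ is represented by the adjoint $\hat v^s:S^{sd}\to\operatorname{Map}_*(P,P)$ of the iterate $v^s:\Sigma^{sd}P\to P$. By Lemma 7 and (2), for some $s\ge1$ the map
$$A_+\wedge S^{sd}\to\operatorname{Map}_*(P,P)\wedge S^V,\qquad a\wedge z\mapsto\hat v^s(z)\wedge0,$$
is equivariantly null. Smash with $P$, compose with evaluation, and pull back along $X\to A$. We find that
$$e_{P,V}\circ(1\wedge v^s):X_+\wedge\Sigma^{sd}P\to P\wedge S^V$$
is equivariantly null. Hence $e_{P,V}$ extends to a pointed $G$-map
$$g:X_+\wedge F\to P\wedge S^V,$$
where $F\supset P$ is the mapping cone of $v^s$.

The complex $F$ has type at least two. By Lemma 6 there are $V'$ with $\|V'\|<\delta/2$ and an equivariant null-homotopy $H_\tau$ of $e_{F,V'}$. Consider the composite
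$$X_+\wedge P\longrightarrow X_+\wedge F\wedge S^{V'}\xrightarrow{\ g\wedge1\ }P\wedge S^{V+V'},$$
where the first map sends $x\wedge y$ to $x\wedge H_\tau(x\wedge y)$. It is an equivariant null-homotopy of $e_{P,V+V'}$, and $\|V+V'\|<\delta$. ∎

## 5. Proof of Proposition 4

We first show that a map to a representation sphere extends over a cone on a negligible complex, at an arbitrarily small cost in density. Products carry the diagonal action, and $CP$ is the unreduced cone on $P$.

**Lemma 9.** *Let $A$ be a $G_j$-complex and let $P$ be negligible. Let $A'=A\cup_\varphi(G_j\times CP)$, where $\varphi:G_j\times P\to A$ is equivariant. If there is a $G$-map $\psi:X\times A\to S(U)$, then for every $\delta>0$ there is a $G$-map $X\times A'\to S(U+V)$ with $\|V\|<\delta$.*

*Proof.* Choose $V$ with $\|V\|<\delta$ and $e_{P,V}$ equivariantly null. Let $D(V)$ be the unit disc. Regard the join $P*S(V)$ as $P\times D(V)$ with $P\times\{w\}$ collapsed to a point for each $w\in S(V)$. Collapsing the equivariantly contractible subcomplex $\{*\}\times D(V)$ gives a $G$-homotopy equivalence $P*S(V)\to P\wedge S^V$.

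It follows that the map $X\times P\to P*S(V)$, $(x,y)\mapsto[y,0]$, is equivariantly homotopic to a constant. It therefore extends to a $G$-map $\rho:X\times CP\to P*S(V)$.

On $X\times A$ use the map $(\psi,0)$. For $(\gamma,z)\in G_j\times CP$, write $\rho(x,z)=[y,w]$ and send $(x,\gamma,z)$ to
$$\Big(\sqrt{1-|w|^2}\;\psi\big(x,\varphi(\gamma,y)\big),\ w\Big)\in S(U+V).$$
This does not depend on $y$ when $|w|=1$. It is continuous and equivariant, and it agrees with $(\psi,0)$ when $z\in P$. ∎

Next we build a contractible free complex from cones on Moore spaces.

**Lemma 10.** *For every $j$ there are free $G_j$-complexes $A_0\subset A_1\subset\cdots$ with contractible union, such that $\dim A_0=r_0$ and each $A_{s+1}$ is obtained from $A_s$ by attaching one $G_j\times CP^r(\ell)$, with $r\ge r_0$ and $\ell$ prime.*

*Proof.* Start with the simplicial join of $r_0$ copies of the free $G_j$-set $G_j\times\mathbb N$. It is a countable free complex of dimension $r_0-1$, and it is $(r_0-2)$-connected. Its top rational homology is $Q^{\otimes r_0}$, where $Q$ is the kernel of the augmentation $\mathbb Q[G_j\times\mathbb N]\to\mathbb Q$.

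Every irreducible rational representation of $G_j$ occurs in $Q$ with countably infinite multiplicity. So $Q$ is a free $\mathbb Q[G_j]$-module, and hence so is $Q^{\otimes r_0}$. Choose a basis of the latter consisting of integral classes. These classes are spherical by the Hurewicz theorem. Attach one free orbit of $r_0$-cells along each of them. The resulting complex $A_0$ is countable, free, $(r_0-2)$-connected and rationally acyclic.

By Serre's theorem, any complex $A$ with these four properties has countable torsion homotopy groups. An element of $\pi_i(A)$ killed by a prime $\ell$, with $i\ge r_0-1$, extends to a cellular map $P^{i+1}(\ell)\to A$. Attaching $G_j\times CP^{i+1}(\ell)$ along the translates of this map kills the element and preserves the four properties.

Use a diagonal enumeration to perform these attachments one at a time, so that every element of prime order in every $\pi_i(A_s)$ dies at some later stage. The homotopy groups of the union are torsion. An element of prime order in one of them would come from an element of the same order at a finite stage, and all such elements have been killed. So all homotopy groups of the union vanish. ∎

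*Proof of Proposition 4.* Choose $j$ with $r_0p^{-j}<\delta/2$, and take the complexes of Lemma 10. Their union is contractible, so it receives an equivariant map from the finite free complex $S(n_jL_j)$. The image lies in some $A_s$. We obtain a $G$-map $\alpha:X\to A_s$.

Since $A_0$ is free of dimension $r_0$, and $S(r_0L_j)$ is $(2r_0-2)$-connected, there is an equivariant map $A_0\to S(r_0L_j)$. Compose it with the projection $X\times A_0\to A_0$. Now apply Lemma 9 $s$ times, with densities summing to less than $\delta/2$. This gives a $G$-map $X\times A_s\to S(V)$ with $\|V\|<\delta$. Precompose it with $x\mapsto(x,\alpha(x))$. ∎

## 6. Proof of Theorem 3

What remains is general position, as in the delay embedding theorem of Sauer, Yorke and Casdagli [SYC], followed by a Baire argument.

**Lemma 11.** *Let $Y$ be a real representation of some $G_i$, of finite dimension $D$. Let $0<\eta<1/2$, let $\|V\|<\eta/(D+4)$, and put $Z=Y\times S(V)$. Then every linear form on $Y\oplus V$ is a limit, uniformly on compact sets, of real polynomials $h$ such that:*

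* (i) $h^{\mathbb Z}$ *is injective on* $Z$;
* (ii) $h$ *vanishes on at most a fraction $\eta$ of each orbit in $Z$.*

*Proof.* Write $V=\sum a_kL_k$ and $\delta=\eta/(D+4)$. Let $Z_j$ be the set of points of least period $p^j$. It is an open subset of the manifold $Y^{p^jG}\times S(\sum_{k\le j}a_kL_k)$. If it is nonempty, then $a_k\ge1$ for some $k\le j$, so $\delta p^j>1$. Hence
$$\dim Z_j\le D+2\sum_{k\le j}a_k\le D+4\delta p^j\le\eta p^j .$$

Only finitely many periods occur. Let $\mathcal P$ be the space of polynomials up to a fixed degree, large enough to interpolate arbitrary values on any two orbits. A polynomial $h\in\mathcal P$ that violates (i) or (ii) satisfies one of the following systems of linear equations.

* $h(T^az)=h(T^az')$ for $0\le a<p^j$, where $z\in Z_j$ and $z'\in Z_{j'}$ lie in different orbits and $j'\le j$. The system has rank $p^j$. The pairs $(z,z')$ form a manifold of dimension at most $2\eta p^j<p^j$.
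* $h(T^az)=h(T^{a+b}z)$ for all $a$, where $z\in Z_j$ and $0<b<p^j$ is fixed. The rank is $p^j-\gcd(b,p^j)\ge p^j/2>\dim Z_j$.
* $h(T^az)=0$ for $a$ in a fixed subset of $G_j$ with more than $\eta p^j$ elements, where $z\in Z_j$. Again the rank exceeds $\dim Z_j$.

In each of these finitely many cases, the pairs consisting of a parameter and a solution $h$ form a smooth manifold of dimension less than $\dim\mathcal P$. Its projection to $\mathcal P$ has measure zero. So almost every $h\in\mathcal P$ satisfies (i) and (ii). ∎

*Proof of Theorem 3.* For $\epsilon>0$, let $\mathcal O_\epsilon$ be the set of $f\in C(X,\mathbb R)$ such that:

* $f^{\mathbb Z}(x)\ne f^{\mathbb Z}(x')$ whenever $\operatorname{dist}(x,x')\ge\epsilon$;
* for some $N$, every orbit segment of length $N$ contains fewer than $\epsilon N$ zeros of $f$.

Both conditions are open, by compactness of $X$. We show that $\mathcal O_\epsilon$ is dense.

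Averaging over the subgroups $p^iG$ shows that functions invariant under an open subgroup are dense in $C(X,\mathbb R)$. Let $f_0$ be such a function. By compactness, there are finitely many further such functions $f_1,\dots,f_s$ that together separate all pairs of points at distance at least $\epsilon$. Choose $i$ so that $f_0,\dots,f_s$ are all invariant under $p^iG$. Then
$$\pi(x)=\big(f_k(T^ax)\big)_{0\le k\le s,\ a\in G_i}$$
is an equivariant map to a finite-dimensional representation $Y$ of $G_i$, and $f_0$ is one of its coordinates.

Take $0<\eta<\min(\epsilon,1/2)$. Proposition 4 gives a $G$-map $\psi:X\to S(V)$ with $\|V\|<\eta/(\dim Y+4)$. Apply Lemma 11 to the coordinate form that gives $f_0$. The resulting functions $h\circ(\pi,\psi)$ approximate $f_0$ uniformly. They lie in $\mathcal O_\epsilon$, with $N$ a common period of $Y\times S(V)$. So $\mathcal O_\epsilon$ is dense.

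By Baire's theorem, $\mathcal O=\bigcap_k\mathcal O_{1/k}$ is a dense $G_\delta$. For $f\in\mathcal O$, the map $f^{\mathbb Z}$ is injective, hence an embedding. After rescaling $f$, it is an embedding in $[0,1]^{\mathbb Z}$. Moreover, $f^{-1}(0)$ is null for every invariant probability measure.

Finally, given an open set $U$ and a point $x\in U$, choose $f\in\mathcal O$ with $f(x)>0$ and $f<0$ outside $U$. Then $\{f>0\}$ is a neighbourhood of $x$ inside $U$, and its boundary lies in $f^{-1}(0)$. This is the small boundary property. ∎
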